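\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\an}{{\operatorname{an}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\car}{\operatorname{char}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Cor}{\operatorname{Cor}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Th}{Theorem}
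\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[lemma]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}
\title{Unramified cohomology and degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that universal triviality of unramified cohomology specialises, just as universal triviality of $CH_0$ does. As a consequence, a very general complex hypersurface of dimension $n\ge 3$ and degree at least $\log_2n+2$ has a nonconstant unramified class over a rational function field. The proof rests on an algebraisation theorem for Galois cohomology classes on Berkovich spaces.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Fix an integer $m\ge 2$. For a field $F$ in which $m$ is invertible, write $h_q(F)=K_q^M(F)/m$; by the norm residue theorem \cite{voe}, this is $H^q(F,\mu_m^{\otimes q})$. Varieties will be geometrically integral. The \emph{unramified cohomology} \cite{cto} of a smooth projective $F$-variety $X$ is
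\[H^q_\nr(X)=\Ker\Big(h_q(F(X))\to\bigoplus_{D}h_{q-1}(F(D))\Big),\]
where $D$ runs through the prime divisors of $X$. A class is \emph{constant} if it comes from $h_q(F)$. The unramified cohomology of $X$ is \emph{universally trivial} if $H^q_\nr(X_{F'})$ consists of constant classes for every $q$ and every extension $F'/F$. This holds if $X$ is universally $CH_0$-trivial, for instance stably rational.

Artin and Mumford \cite{am} and Colliot-Th\'el\`ene and Ojanguren \cite{cto} proved irrationality by writing down nonconstant classes. The degeneration method of Voisin \cite{voisin}, developed by Colliot-Th\'el\`ene and Pirutka \cite{ctp}, Totaro \cite{totaro} and Schreieder \cite{sch}, reaches many more varieties. There the obstruction lives on a special fibre, and what one learns about the generic fibre is that it is not universally $CH_0$-trivial. By Merkurjev's theorem \cite{merk}, the generic fibre then has a nonconstant unramified element in \emph{some} cycle module, but that module is built from its own zero-cycles. Does it have one in Galois cohomology?

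The obstruction itself need not deform. On a smooth complex Fano hypersurface $X$, every class in $H^q_\nr(X_F)$ which comes from \'etale cohomology is constant: this follows from the K\"unneth formula and \cite{ctv}. If $\dim X\ge 5$, all classes of degree $\le 3$ are constant \cite{ct}. The closest positive result is due to Voisin \cite{voisin}, who used the intermediate Jacobian to find nonconstant classes of degree $3$ on certain desingularised quartic double solids, over an extension of $\C$.

We show that the answer is yes in any dimension, provided that one goes high enough in degree. Here is the main application; for $X$ over $\C$, it sharpens the conclusion of \cite{sch}.

\begin{Th}\label{t1}
Let $m=2$, and let $X\subset\P^{n+1}_\C$ be a very general hypersurface of dimension $n\ge3$ and degree $d\ge\log_2n+2$. Then $H^q_\nr(X_F)$ contains a nonconstant class for some $q$ and some rational function field $F=\C(u_1,\dots,u_r)$.
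\end{Th}

In the next two theorems, $R$ is a complete discrete valuation ring with algebraically closed residue field $k$ and fraction field $K$ of characteristic $0$, and $\sX$ is a flat projective $R$-scheme whose generic fibre is a smooth variety $X$. The first has the hypotheses of \cite{ctp}.

\begin{Th}\label{t2}
Suppose that $\car k=0$ and that $Y=\sX_k$ is integral. Let $\phi:Z\to Y$ be a birational morphism from a smooth projective variety, such that $\phi_*:CH_0(Z_F)\to CH_0(Y_F)$ is bijective for all $F/k$. If the unramified cohomology of $X_{\bar K}$ is universally trivial, then so is that of $Z$.
\end{Th}

The second deals with Schreieder's vanishing condition \cite{sch}, and with the differential forms of Koll\'ar and Totaro \cite{kollar,totaro}.

\begin{Th}\label{t3}
Let $U$ be a nonempty smooth connected open subscheme of $\sX_k$, and let $Z$ be a smooth projective compactification of $U$. Assume one of the following.
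\begin{enumerate}
\item The integer $m$ is invertible in $k$ and, for some extension $k'/k$, there is a nonconstant $\alpha\in H^q_\nr(Z_{k'})$ which vanishes at every point of $(Z-U)_{k'}$.
\item We have $m=p=\car k$, and there is a nonzero $\omega\in H^0(Z,\Omega^q)$, $q\ge1$, whose image in $\Omega^q_{k(z)}$ is $0$ for every point $z$ of $Z-U$.
\end{enumerate}
Then the unramified cohomology of $X_{\bar K}$ is not universally trivial.
\end{Th}

In particular, universal triviality specialises in smooth projective families whenever $m$ is invertible in $k$.

Both theorems come from a statement of GAGA type. Let now $K$ be any field of characteristic $0$ which is complete for a nontrivial non-archimedean absolute value, and in which $-1$ is an $m$-th power. Write $K_N$ for the completion of $K(t_1,\dots,t_N)$ for the Gauss norm, and set
\[\tau_N=\{t_1,\dots,t_N\}\in h_N(K_N).\]
Let $X^\an$ be the Berkovich space of a $K$-variety $X$, and let $\sH(x)$ be the completed residue field of a point $x$. A \emph{local class} of degree $q$ is a family of elements $a(x)\in h_q(\sH(x))$, $x\in X^\an$, which is given in a neighbourhood of each point by a sum of symbols of invertible algebraic functions. Local classes pull back under extension of scalars.

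\begin{Th}\label{t4}
Let $a$ be a local class of degree $q$ on a smooth projective $K$-variety $X$. Then there exist $N$ and $A\in H^{q+N}_\nr(X_{K_N})$ such that
\[A(x)=\tau_N\cdot a(x)\quad\text{for all } x\in (X_{K_N})^\an.\]
\end{Th}

The models for Theorem \ref{t4} are the theorems of Mah\'e \cite{mahe} and of Colliot-Th\'el\`ene and Parimala \cite{ctpa}, which separate the components of a real variety by unramified classes of high degree. The symbol $\tau_N$ takes the place of $\{-1,\dots,-1\}$. Our main tool is a partition of unity for $\tau_N$ (Proposition \ref{p.part}), obtained from the Steinberg relation for a diagonal form of degree $m$. Diagonal forms were used to split symbols by Krashen and Matzri \cite{km} and by Schreieder \cite{sch2}.

We do not prove that universally trivial unramified cohomology implies universal $CH_0$-triviality for every rationally connected variety. Our results treat the varieties whose obstruction comes from a degeneration as above; the general question remains open (see \S\ref{s.q}).

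\section{Some results on unramified cohomology}

For a commutative ring $A$, let $h_*(A)$ be the tensor algebra of $A^*/A^{*m}$ over $\Z/m$, divided by the relations $\{u,1-u\}=0$ for $u,1-u\in A^*$.

Let $Y$ be a smooth connected scheme over an infinite field $F$ in which $m$ is invertible, and let $y\in Y$. A regular system of parameters at $y$ defines a valuation ring $W$ of $F(Y)$, composed of discrete valuations, which dominates $\sO_{Y,y}$ and has residue field $F(y)$. It also defines a ring homomorphism \cite[\S2]{milnor}
\begin{equation}\label{e.sp}
\spe:h_*(F(Y))\to h_*(F(y)),\qquad \spe\{u\}=\{\bar u\}\text{ for }u\in W^*.
\end{equation}

\begin{lemma}\label{l.val}
If $\alpha\in h_q(F(Y))$ has no residues on $Y$, then it comes from $h_q(\sO(U))$ for some affine neighbourhood $U$ of $y$.
\end{lemma}

\begin{proof}
By \cite{bo}, $\alpha$ comes from $H^q(\sO_{Y,y},\mu_m^{\otimes q})$. This group is generated by symbols, by \cite[\S7]{kerz} and \cite{voe}.
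\end{proof}

The image of such a lift in $h_q(F(y))$ equals $\spe(\alpha)$, so it depends on no choice. This is the \emph{value} $\alpha(y)$.

Let $L$ be a complete non-archimedean field, with $m$ invertible in its residue field $\tilde L$. By Hensel's lemma, lifting units gives a ring homomorphism
\[\iota:h_*(\tilde L)\to h_*(L).\]
If the valuation is discrete, then $\partial\circ\iota=0$ and $\spe\circ\iota$ is the identity.

\begin{lemma}\label{l.pair}
Let $Z$ be a smooth projective variety over a field $F$ of characteristic $0$, and let $\alpha\in H^q_\nr(Z)$.

a) The formula $\langle\alpha,z\rangle=\Cor_{L(z)/L}\alpha(z)$ defines homomorphisms $CH_0(Z_L)\to h_q(L)$, natural in the extension $L/F$.

b) If $L$ is complete for a discrete valuation trivial on $F$, then $\langle\alpha,z\rangle=\iota\langle\alpha,\tilde z\rangle$, where $\tilde z\in CH_0(Z_{\tilde L})$ is the specialisation of $z$.
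\end{lemma}

\begin{proof}
For a), see \cite[\S2]{merk}. In b), we may take for $z$ a closed point. Let $M$ be its residue field and $e$ the ramification index of $M/L$. Then $z$ reduces to a point $z_0\in Z(\tilde M)$, and $\tilde z$ is $e$ times the direct image of $z_0$. Lemma \ref{l.val} gives $\alpha(z)=\iota\,\alpha(z_0)$. Finally $\Cor_{M/L}\circ\iota=e\,\iota\circ\Cor_{\tilde M/\tilde L}$, as one sees by passing through the maximal unramified subextension.
\end{proof}

\begin{lemma}\label{l.bc}
Let $X$ be a smooth projective variety over an algebraically closed field $k_0$ of characteristic $0$, whose unramified cohomology is not universally trivial.

a) The same holds for $X_{k_1}$, for any extension $k_1/k_0$.

b) There is a nonconstant unramified class over some field $k_0(u_1,\dots,u_r)$.
\end{lemma}

\begin{proof}
Let $A\in H^q_\nr(X_F)$ be nonconstant.

a) Suppose that $A$ becomes constant over the fraction field of $F\otimes_{k_0}k_1$. Then it does so over $F(T)$ for some smooth $k_0$-variety $T$. Choose a rational point of $T$ and parameters there. The maps \eqref{e.sp} for $T_F$ and $T_{F(X)}$ are compatible, and the latter is the identity on $h_*(F(X))$. So $A$ is constant, a contradiction.

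b) A class has only finitely many nonzero residues, so a limit argument allows us to take $F$ finitely generated. Write $F=F_0(\theta)$, with $F_0/k_0$ purely transcendental and $\theta$ algebraic. The class
\[A'=\Cor_{F(u)/F_0(u)}(A\cdot\{u-\theta\})\]
is unramified on $X_{F_0(u)}$. Its residue at the place of $F_0(X)(u)$ defined by $\theta$ is $\pm A$. Hence $A'$ is not constant.
\end{proof}

\section{Partitions of unity}

\begin{lemma}\label{l.st}
Let $E$ be a field in which $-1$ is an $m$-th power. Let $t_1,\dots,t_N\in E^*$ and $g_1,\dots,g_N\in E$ be such that $G=\sum t_ig_i^m\ne0$. Set
\[\tau=\{t_1,\dots,t_N\},\qquad e_i=\{t_1,\dots,t_{i-1},G,t_{i+1},\dots,t_N\}.\]

a) We have $\tau=e_1+\dots+e_N$ and $\tau\cdot\{G\}=0$ in $h_*(E)$.

b) Fix $i$, and let $y=g_i^m+\sum_{j\ne i}c_jg_j^m$ with $c_j\in E$. Assume that the elements $w_j=1-c_jt_i/t_j$ are nonzero, and let $I$ be the ideal of $h_*(E)$ generated by the $\{w_j\}$. If $y=0$, then $e_i\in I$. If $y\ne0$, then $e_i\cdot\{y\}\in I$.
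\end{lemma}

\begin{proof}
a) The nonzero elements among the $t_ig_i^m/G$ add up to $1$, so their symbol vanishes \cite[Lemma 1.3]{milnor}. \emph{A fortiori}
\[\prod_{i=1}^N(\{t_i\}-\{G\})=0.\]
We have $\{G,G\}=\{G,-1\}=0$. Expanding the product gives the first formula, and multiplying it by $\{G\}$ gives the second.

b) Apply the second formula of a) to the expression
\[G=t_iy+\sum_{j\ne i}t_jw_jg_j^m.\]
If $y=0$, we get $\prod_{j\ne i}\{t_jw_j\}\cdot\{G\}=0$, hence $e_i\in I$. If $y\ne0$, we get $\{t_1,\dots,t_iy,\dots,t_N,G\}\in I$. Subtracting $\tau\cdot\{G\}=0$ leaves $-e_i\cdot\{y\}$.
\end{proof}

In the rest of this section and in the next one, $K$ is as in Theorem \ref{t4} and $K^\circ$ is its valuation ring. We fix $c\in K$ with
\[0<|c|<|m^2\,m!|.\]
In any complete extension of $K$, an element $1+z$ with $|z|<|m|^2$ is an $m$-th power.

For an extension $E/K$, let $\sV(E/K)$ be the set of valuation rings $V$ of $E$ such that $K^\circ\subset V$ and $c\in\fm_V$. It is closed in the Zariski--Riemann space of $E$ over $K^\circ$, hence quasi-compact. For $V\in\sV(E/K)$, let
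\[J_V\subset h_*(E)\]
be the ideal generated by the elements $\{1+c^2z\}$, $z\in V$.

An \emph{$N$-extension} of $E$ will mean a common extension $E'$ of $E$ and $K_N$ over $K$, in which $t_1,\dots,t_N$ are linearly independent over $E$.

\begin{prop}\label{p.part}
Let $S_1,\dots,S_r$ be finite subsets of $E^*$ such that, for every $V\in\sV(E/K)$, one of them is contained in $\fm_V$. Then there exists $N$ such that, over any $N$-extension $E'$, one can write
\[\tau_N=\rho_1+\dots+\rho_r\quad\text{in } h_N(E')\]
with the following properties.
\begin{enumerate}
\item If $f\in S_\nu$ and $1+cf\ne0$, then $\rho_\nu\cdot\{1+cf\}=0$.
\item If $V\in\sV(E'/K_N)$ and $c^3S_\nu\not\subset V$, then $\rho_\nu\in J_V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f_1,\dots,f_l$ be the elements of $\bigcup S_\nu$. For $\epsilon\in\{\pm1\}^l$, write $f^\epsilon=(f_1^{\epsilon_1},\dots,f_l^{\epsilon_l})$. Say that $\epsilon$ has \emph{type $\nu$} if $\epsilon_k=1$ whenever $f_k\in S_\nu$.

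If $c$ is not invertible in $K^\circ[f^\epsilon]$, this ring is contained in some $V\in\sV(E/K)$. Then $S_\nu\subset\fm_V$ for some $\nu$, which forces $\epsilon$ to have type $\nu$. So each $\epsilon$ which has no type gives a relation
\begin{equation}\label{e.empty}
1+cP_\epsilon(f^\epsilon)=0,\qquad P_\epsilon\in K^\circ[T_1,\dots,T_l].
\end{equation}
Let $\delta\ge1$ bound the degrees of the $P_\epsilon$.

For any $\epsilon$, let $\sG_\epsilon$ be the finite set of nonempty sums of at most $m$ monomials
\[\prod_kT_k^{-\epsilon_kd_k},\qquad 0\le d_k\le\delta,\]
repetitions being allowed. Make a list of all pairs $(\epsilon,g)$ with $g\in\sG_\epsilon$, in which each pair occurs twice, and let $N$ be its length. If $(\epsilon,g)$ is the $i$-th pair, set $\epsilon(i)=\epsilon$ and $g_i=g(f_1,\dots,f_l)\in E$.

We claim that, for any $i$ and any $P\in K^\circ[T_1,\dots,T_l]$ of degree $\le\delta$,
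\begin{equation}\label{e.span}
m!\,g_i^m\,P(f^{\epsilon(i)})=\sum_{j\ne i}b_jg_j^m\quad\text{for some } b_j\in K^\circ.
\end{equation}
Indeed, $g_i^mP(f^{\epsilon(i)})$ is a $K^\circ$-linear combination of monomials in the $f_k$ with exponents in $[-m\delta,m\delta]$. Such a monomial is a product $\mu_1\cdots\mu_m$ of monomials coming from one and the same $\sG_\epsilon$, and
\[m!\,\mu_1\cdots\mu_m=\sum_{\emptyset\ne H\subset\{1,\dots,m\}}(-1)^{m-|H|}\Big(\sum_{h\in H}\mu_h\Big)^m.\]
The index $i$ can be avoided because each pair was listed twice.

Some $g_i$ equals $1$, so $G=\sum t_ig_i^m$ is nonzero in $E'$. Lemma \ref{l.st} a) gives $\tau_N=\sum e_i$.

Apply Lemma \ref{l.st} b) to $y=g_i^m(1+cP(f^{\epsilon(i)}))$. By \eqref{e.span}, we may take $c_j=cb_j/m!$. Then $|c_jt_i/t_j|<|m|^2$, so the $w_j$ are $m$-th powers in $K_N$ and $I=0$. Thus either $e_i=0$, or $1+cP(f^{\epsilon(i)})\ne0$ and
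\begin{equation}\label{e.kill}
e_i\cdot\{1+cP(f^{\epsilon(i)})\}=0.
\end{equation}
By \eqref{e.empty}, it follows that $e_i=0$ if $\epsilon(i)$ has no type. Choose a type for each of the other $\epsilon$, and let $\rho_\nu$ be the sum of those $e_i$ for which the chosen type of $\epsilon(i)$ is $\nu$. Then $\tau_N=\sum\rho_\nu$, and (i) is \eqref{e.kill} with $P=T_k$.

For (ii), let $f_k\in S_\nu$ with $c^3f_k\notin V$, so that $f_k^{-1}\in c^3V$. If $\epsilon(i)$ has type $\nu$, then \eqref{e.span} with $P=T_k$ reads
\[g_i^m+\sum_{j\ne i}c_jg_j^m=0,\qquad c_j=-\frac{b_j}{m!\,f_k}\in c^2V.\]
The $t_j$ are units of $V$, so Lemma \ref{l.st} b) gives $e_i\in J_V$.
\end{proof}

\begin{prop}\label{p.hasse}
Let $\beta\in h_q(E)$ belong to $J_V$ for every $V\in\sV(E/K)$. Then, for all large $N$, we have $\tau_N\cdot\beta=0$ over any $N$-extension of $E$.
\end{prop}

\begin{proof}
By quasi-compactness, there are finite sets $Z_1,\dots,Z_r\subset E^*$ such that every $V$ contains one of them and, for each $\nu$, $\beta$ is in the ideal generated by the $\{1+c^2z\}$, $z\in Z_\nu$. Apply Proposition \ref{p.part} to $S_\nu=cZ_\nu$. By (i), $\rho_\nu\cdot\beta=0$ for all $\nu$. This proves the assertion for one value of $N$, hence for all larger ones.
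\end{proof}

\section{Local classes: proof of Theorem \ref{t4}}

\subsection{Preparations}
A point $x\in X^\an$ consists of a point $\xi\in X$, its support, and an absolute value on $K(\xi)$ extending that of $K$. For $U\subset X$ affine, $U^\an$ has the coarsest topology making the functions $|u|$, $u\in\sO(U)$, continuous. Since $X$ is projective, $X^\an$ is compact \cite[\S3.4]{berk}.

Each $V\in\sV(K(X)/K)$ defines a point $x_V\in X^\an$. Its support $\xi$ is the centre of the valuation ring $V[1/c]\supset K$, and
\[|u(x_V)|=\inf\{|c|^{i/j}\mid i\in\Z,\ j\ge1,\ u^j\in c^iV\},\qquad u\in\sO_{X,\xi}.\]
In particular, $|u(x_V)|<1$ implies $u\in\fm_V$.

\begin{lemma}\label{l.app}
Let $x\in X^\an$ have support $\xi$, and let $\sigma\in h_q(\sO_{X,\xi})$ have image $\sigma(x)=0$ in $h_q(\sH(x))$.

a) We have $\sigma(x')=0$ for all $x'$ near $x$.

b) If $x=x_V$, the image of $\sigma$ in $h_q(K(X))$ lies in $J_V$.
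\end{lemma}

\begin{proof}
Let $J$ be the two-sided ideal of $h_*(\sO_{X,\xi})$ generated by the elements $\{1+c^2z\}$ with $|z(x)|<1$. Given $b\in\sH(x)^*$, choose $u\in\sO_{X,\xi}^*$ with $|u(x)/b-1|<|c|^2$. The class of $\{u\}$ modulo $J$ depends only on $b$, and is additive in $b$. If $b\ne1$, we may take $u$ so close to $b$ that $1-u$ is a valid choice for $1-b$. So we get a ring homomorphism
\[h_*(\sH(x))\to h_*(\sO_{X,\xi})/J\]
which sends $\sigma(x)$ to the class of $\sigma$. Therefore $\sigma\in J$, and b) follows.

An expression of $\sigma$ as an element of $J$ holds on a Zariski neighbourhood of $\xi$ and involves finitely many $z$. The conditions $|z|<1$ are open and make $1+c^2z$ an $m$-th power in $\sH(x')$. This gives a).
\end{proof}

\begin{lemma}\label{l.closed}
Let $\Omega\subset X^\an$ be open, and let $a(x)\in h_q(\sH(x))$ be given for $x\in\Omega$. Suppose that $\Omega$ is covered by finitely many closed subsets $C_i$ of $X^\an$, with $C_i\subset U_i^\an$ for affine open $U_i\subset X$, and that $a$ is given on $C_i\cap\Omega$ by some $\sigma_i\in h_q(\sO(U_i))$. Then $a$ is a local class on $\Omega$.
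\end{lemma}

\begin{proof}
A small neighbourhood of $x\in\Omega$ meets only those $C_i$ which contain $x$. The corresponding $\sigma_i$ agree at $x$, hence near $x$ by Lemma \ref{l.app} a).
\end{proof}

\subsection{Gluing}
Let $x\in X^\an$. Choose an affine open $U\subset X$, a neighbourhood $\Omega\subset U^\an$ of $x$, and $\sigma\in h_q(\sO(U))$ which gives $a$ on $\Omega$. After shrinking $U$ and $\Omega$, we may assume that
\[\Omega=\{x'\in U^\an\mid |u(x')|<1\text{ for all }u\in\Phi\},\]
where $\Phi$ is a finite set of nonzero generators of the $K$-algebra $\sO(U)$. Indeed, an inequality $|v|<r$ or $|v|>r$ which holds at $x$ follows from one of the form $|c^iv^j|<1$, $i,j\in\Z$, which also holds at $x$. One can then add generators of $\sO(U)$, multiplied by high powers of $c$.

Choose $M$ such that $x$ lies in the open set
\[\Omega'=\{x'\in U^\an\mid |u(x')|^M<|c|^4\text{ for all }u\in\Phi\}\subset\Omega,\]
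and set $S=\{u^M/c^4\mid u\in\Phi\}$. For $V\in\sV(K(X)/K)$, we have
\begin{equation}\label{e.two}
x_V\in\Omega'\ \Rightarrow\ S\subset\fm_V,\qquad c^3S\subset V\ \Rightarrow\ x_V\in\Omega.
\end{equation}
The first implication is clear. In the second, $u^M\in cV$ for all $u\in\Phi$. So $\sO(U)\subset V[1/c]$, the support of $x_V$ is in $U$, and $|u(x_V)|<1$.

By compactness, there are finitely many such data $(\sigma_\nu,\Omega_\nu,\Omega'_\nu,S_\nu)$ for which the $\Omega'_\nu$ cover $X^\an$. By \eqref{e.two}, Proposition \ref{p.part} applies with $E=K(X)$ and $E'=K_N(X)$. Set
\[A_0=\sum_\nu\rho_\nu\cdot\sigma_\nu\in h_{q+N}(K_N(X)).\]

For $V\in\sV(K_N(X)/K_N)$, write $x_V$ for the point of $X^\an$ defined by $V\cap K(X)$. We claim that
\begin{equation}\label{e.cong}
A_0\equiv\tau_N\cdot\sigma_\mu\pmod{J_V}\quad\text{whenever }x_V\in\Omega_\mu.
\end{equation}
Indeed, the difference is $\sum_\nu\rho_\nu\cdot(\sigma_\nu-\sigma_\mu)$. If $c^3S_\nu\not\subset V$, then $\rho_\nu\in J_V$. Otherwise $x_V\in\Omega_\nu$ by \eqref{e.two}, so $\sigma_\nu-\sigma_\mu\in J_V$ by Lemma \ref{l.app} b).

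\subsection{Killing the residues}
Let $D$ be a prime divisor of $X_{K_N}$, with local ring $\sO_D$ and residue map $\partial_D$. Let $\bar V\in\sV(K_N(D)/K_N)$, and let $V$ be its inverse image in $\sO_D$. Then $V\in\sV(K_N(X)/K_N)$.

The elements $1+c^2z$, $z\in V$, are units of $\sO_D$, so $\partial_D(J_V)\subset J_{\bar V}$. If $x_V\in\Omega_\mu$, the entries of $\sigma_\mu$ are units of $V[1/c]\subset\sO_D$, so $\partial_D(\tau_N\cdot\sigma_\mu)=0$. By \eqref{e.cong},
\[\partial_DA_0\in J_{\bar V}\quad\text{for all }\bar V\in\sV(K_N(D)/K_N).\]

Apply Proposition \ref{p.hasse}, over the base field $K_N$, to the finitely many nonzero $\partial_DA_0$, and let $N'$ be large enough for all of them. Put $L=(K_N)_{N'}=K_{N+N'}$. The function field of any component of $D_L$ is an $N'$-extension of $K_N(D)$. Hence
\[A=(-1)^{NN'}\{t_{N+1},\dots,t_{N+N'}\}\cdot A_0\]
has no residue along such a component. The other prime divisors of $X_L$ dominate $X_{K_N}$, and $A$ has no residue along them either. Thus $A$ is unramified on $X_L$.

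\subsection{The values of $A$}
Let $x\in(X_L)^\an$ have support $\xi$. Choose $W$ and $\spe$ at $\xi$ as in \eqref{e.sp}, and let
\[V=\{u\in W\mid|\bar u(x)|\le1\}\in\sV(L(X)/L).\]
The point of $X^\an$ defined by $V$ is the image of $x$; say it lies in $\Omega_\mu$. By \eqref{e.cong}, $A\equiv\tau_{N+N'}\cdot\sigma_\mu$ modulo $J_V$. The composition
\[h_*(L(X))\xrightarrow{\spe}h_*(L(\xi))\to h_*(\sH(x))\]
kills $J_V$, because $|c|^2<|m|^2$. It sends $A$ to $A(x)$ and $\sigma_\mu$ to $a(x)$. This proves Theorem \ref{t4}.\qed

\section{Degenerations: proof of Theorems \ref{t2} and \ref{t3}}

\subsection{Preparations}
The two lemmas below serve only for Theorem \ref{t3} (ii). Let $m=p$ be prime, and let $L$ be a complete non-archimedean field of characteristic $0$ and residue characteristic $p$, containing the $2p$-th roots of unity. Set $\lambda=\zeta_p-1$. Differential forms are absolute.

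The first lemma is in \cite{kato,bk} for discrete valuations. We check that discreteness is not needed.

\begin{lemma}\label{l.theta}
There is an additive map $\theta:\Omega^q_{\tilde L}\to h_{q+1}(L)$ such that
\[\theta(\bar b\,\dlog\bar u_1\wedge\dots\wedge\dlog\bar u_q)=\{1+\lambda^pb,u_1,\dots,u_q\}\]
whenever $|b|\le1$ and $|u_i|=1$.
\end{lemma}

\begin{proof}
We have $(1+\lambda T)^p=1+\lambda^pH(T)$, where $H$ is integral and reduces to $T^p-T$. By Hensel's lemma, $\chi(b)=\{1+\lambda^pb\}$ vanishes if $|b|<1$. It follows that $\chi(b)$ is additive and depends only on $\bar b$.

If $b$ is a unit, then $\chi(b)\cdot\{b\}=\{1+\lambda^pb,-\lambda^pb\}=0$. If moreover $\bar u=1$, then
\[\chi(b)\cdot\{u\}=\chi(bu)\cdot\{bu\}-\chi(b)\cdot\{b\}=0.\]
So the formula defines a map on $\tilde L\otimes(\tilde L^*)^{\otimes q}$. It kills the tensors with $\bar b=\bar u_1$, and those in which two of the $\bar u_i$ are equal. By \cite[Lemma 4.2]{bk}, the subgroup which they generate contains the kernel of the surjection onto $\Omega^q_{\tilde L}$.
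\end{proof}

When the valuation is discrete, Kato's theorem (\cite{kato}, see also \cite[\S5]{bk}) says that
\begin{equation}\label{e.kato}
\Ker\theta=(1-C)Z^q_{\tilde L},
\end{equation}
where $Z^q$ denotes closed forms and $C$ is the Cartier operator.

\begin{lemma}\label{l.cart}
Let $F$ be finitely generated over a perfect field of characteristic $p$, and let $0\ne\eta\in\Omega^q_F$. If $s$ is an indeterminate, then $s\eta\notin(1-C)Z^q_{F(s)}$.
\end{lemma}

\begin{proof}
Suppose that $s\eta=\gamma-C\gamma$ with $\gamma$ closed. Expand at $s=\infty$:
\[\gamma=\sum_{j\le J}s^j(\gamma_j+\dlog s\wedge\gamma'_j),\qquad\gamma_j\in\Omega^q_F,\ \gamma'_j\in\Omega^{q-1}_F,\]
the term of index $J$ being nonzero. Closedness gives $j\gamma_j=d\gamma'_j$. The operator $C$ kills the terms of index prime to $p$ and divides the other indices by $p$. So $J\ge1$, and $\gamma-C\gamma$ has the same leading term as $\gamma$. Hence $J=1$, $\gamma_1=\eta$ and $\gamma'_1=0$. This contradicts $\gamma_1=d\gamma'_1$.
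\end{proof}

\subsection{Construction of a local class}
Replacing $K$ by a finite extension does not change $\sX_k$, so we may assume that $K$ contains the $2m$-th roots of unity. We treat three cases together.

\emph{Case A} is that of Theorem \ref{t2}. We start from a nonconstant class $\alpha\in H^q_\nr(Z_{k'})$, and let $U\subset Y$ be a dense open subset over which $\phi$ is an isomorphism. \emph{Case B} is that of Theorem \ref{t3} (i). \emph{Case C} is that of Theorem \ref{t3} (ii), and there we set $k'=k(s)$. In all cases, $\sX$ is smooth over $R$ along $U$.

Choose a complete discrete valuation ring $R'\supset R$ with the same uniformiser and with residue field $k'$. Let $K'$ be its fraction field and $\sY$ the special fibre of $\sX_{R'}$. For a point $y\in\sY$, with residue field $\kappa(y)$, define $\beta(y)$ as follows.

In Case A, $y$ has a class $[y]\in CH_0(Y_{\kappa(y)})$, and we set
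\[\beta(y)=\langle\alpha,\phi_*^{-1}[y]\rangle\in h_q(\kappa(y)).\]
In Cases B and C, we set $\beta(y)=0$ for $y\notin U_{k'}$. For $y\in U_{k'}$, we set respectively
\[\beta(y)=\alpha(y)\in h_q(\kappa(y)),\qquad\beta(y)=s\,\omega(y)\in\Omega^q_{\kappa(y)}.\]

The family $\beta$ pulls back to any $\sY$-scheme $T$. Say that it is \emph{regular on $T$} if, Zariski locally on $T$, it is the family of values of a sum of symbols of units (Cases A and B) or of a differential form (Case C).

\begin{lemma}\label{l.reg}
For any $y\in\sY$, there is a projective birational morphism $T\to\overline{\{y\}}$, with $T$ integral, such that $\beta$ is regular on $T$.
\end{lemma}

\begin{proof}
In Case A, take for $T$ a resolution of singularities, and let $\gamma$ be the value of $\beta$ at its generic point. The formula defining $\beta$ makes sense for points of $Y$ with values in any extension $L$ of $k'$. Specialisation of zero-cycles commutes with $\phi_*$. So, for $L$ as in Lemma \ref{l.pair} b), an $L$-point $P$ with reduction $\tilde P$ satisfies
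\[\beta(P)=\iota\,\beta(\tilde P).\]
Applying this to the prime divisors of $T$, we see that $\gamma$ is unramified. Applying it to the successive discrete valuations in \eqref{e.sp}, we see that $\gamma(w)=\beta(w)$ for every $w\in T$. We conclude by Lemma \ref{l.val}.

In Cases B and C, there is nothing to prove if $y\notin U_{k'}$. Otherwise, let $T$ be the closure of $(y,y)$ in $\sY\times_{k'}Z_{k'}$. The diagonal of $U_{k'}$ is closed both in $U_{k'}\times Z_{k'}$ and in $\sY\times U_{k'}$. So a point of $T$ either lies on this diagonal, or has both projections outside $U_{k'}$. By the vanishing hypothesis, $\beta$ coincides on $T$ with the pull-back of $\alpha$, or of $s\omega$, by the second projection.
\end{proof}

Let $\red:(X_{K'})^\an\to\sY$ be the reduction map, which sends $x$ to the centre of the valuation ring of $\sH(x)$. It is anticontinuous: the inverse image of an open set is closed \cite[\S2.4]{berk}. Define
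\[a(x)=\iota\,\beta(\red x)\text{ in Cases A and B},\qquad a(x)=\theta\,\beta(\red x)\text{ in Case C},\]
where $\beta(\red x)$ is first sent to the residue field of $\sH(x)$.

\begin{prop}\label{p.loc}
The family $a$ is a local class on $X_{K'}$.
\end{prop}

\begin{proof}
Fix $x$, let $y=\red x$, and let $T$ be as in Lemma \ref{l.reg}. Then $T$ is the blow-up of $\overline{\{y\}}$ along a closed subscheme not containing $y$ \cite[Th. 8.1.24]{liu}. Let $\sX'$ be the blow-up of $\sX_{R'}$ along the same subscheme. It has the same generic fibre, and $T$ is a closed subscheme of its special fibre. If $\red'$ is its reduction map, then $\Omega={\red'}^{-1}(T)$ is an open neighbourhood of $x$.

Cover $T$ by finitely many affine open subsets $\sU_i$ of $\sX'$, such that $\beta$ is given on $T\cap\sU_i$ by a sum of terms
\[\{\bar u_1,\dots,\bar u_q\},\quad\text{respectively}\quad\bar b\,\dlog\bar u_1\wedge\dots\wedge\dlog\bar u_q.\]
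If the $\sU_i$ are small enough, these functions lift to functions $u_j,b$ on $\sU_i$, with $u_j$ and $1+\lambda^pb$ invertible. Let $\sigma_i$ be the corresponding sum of terms
\[\{u_1,\dots,u_q\},\quad\text{respectively}\quad\{1+\lambda^pb,u_1,\dots,u_q\}.\]
By the definitions of $\iota$ and $\theta$, $a$ is given by $\sigma_i$ on the intersection of $\Omega$ with the closed set ${\red'}^{-1}(\sU_i)$. Now apply Lemma \ref{l.closed}.
\end{proof}

\subsection{End of the proof}
By Theorem \ref{t4}, there is an unramified class $A$ on $X_{K'_N}$ with values $\tau_N\cdot a$. The field $K'_N$ is discretely valued, with the same uniformiser as $K$ and with residue field $k''=k'(t_1,\dots,t_N)$. Finite extensions of $K$ are totally ramified, so $F=K'_N\otimes_K\bar K$ is a field. It is a union of finite extensions $L$ of $K'_N$, all with residue field $k''$.

We show that $A_F$ is not constant. Otherwise $A_L$ would come from some $\gamma\in h_*(L)$, for one such $L$. The generic point of $U_{k''}$ defines a point $x\in(X_L)^\an$. The field $\sH(x)$ is discretely valued, with the same uniformiser as $L$ and with residue field $k''(Z)$. We have
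\begin{equation}\label{e.const}
\gamma=\tau_N\cdot a(x)\quad\text{in }h_*(\sH(x)).
\end{equation}

In Cases A and B, $a(x)=\iota(\alpha)$. Specialising \eqref{e.const} with respect to a uniformiser of $L$, we find that $\{t_1,\dots,t_N\}\cdot\alpha\in h_*(k''(Z))$ comes from $h_*(k'')$. Taking successive residues at $t_N=0,\dots,t_1=0$, we find that $\alpha$ comes from $h_q(k')$. This is a contradiction.

In Case C, Hensel's lemma gives a point $P\in X(K)$ which reduces to a closed point of $U$. Since $\Omega^q_k=0$, we have $a(P)=0$, hence $\gamma=A(P)=0$. So \eqref{e.const} becomes
\[\theta(s\,\omega\wedge\dlog t_1\wedge\dots\wedge\dlog t_N)=0.\]
This contradicts \eqref{e.kato} and Lemma \ref{l.cart}, applied to the field $k(Z)(t_1,\dots,t_N)$. Theorems \ref{t2} and \ref{t3} are proven.\qed

\section{Proof of Theorem \ref{t1}}

We use the following result, which is established in \cite[\S8]{sch} in order to apply \cite[Prop. 3.1]{sch}. For $n\ge3$ and $d\ge\log_2n+2$, there is an integral hypersurface $Y=\{F_0=0\}\subset\P^{n+1}_\C$ of degree $d$ with the following property. On a resolution $Z\to Y$ which is an isomorphism over the smooth locus $U$, there is a nonzero class $\alpha\in H^q_\nr(Z)$, with $m=2$ and $q\ge1$, which vanishes at all points of $Z-U$.

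Let $F_1$ be a complex form of degree $d$ whose coefficients are algebraically independent over those of $F_0$. Take $R=\C[[\pi]]$ and
\[\sX=\{F_0+\pi F_1=0\}\subset\P^{n+1}_R.\]
The coefficients of this equation are algebraically independent over $\Q$; in particular, the generic fibre is smooth. By Theorem \ref{t3} (i), its unramified cohomology over $\bar K$ is not universally trivial.

The same is therefore true of the generic hypersurface of degree $d$, over the algebraic closure of the field generated over $\Q$ by its coefficients. Any complex hypersurface with algebraically independent coefficients is deduced from this one by extension of scalars. Lemma \ref{l.bc} concludes the proof.\qed

\begin{ex}
Ottem \cite{ottem} has constructed a desingularised ten-nodal quartic double solid $X$ which has a cohomological, but no Chow-theoretic, decomposition of the diagonal. Modulo $2$, the double solid has a resolution $Z$ with a nonzero $2$-form $\omega$, whose exceptional divisors are quadric cones. The form $\omega$ vanishes at their generic points because they are rational, and at their other points for reasons of dimension.

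After blowing up the closures of the nodes in the integral model, we may apply Theorem \ref{t3} (ii) and Lemma \ref{l.bc}. So the mod $2$ unramified cohomology of $X$ is not universally trivial, in spite of the cohomological decomposition of the diagonal.
\end{ex}

\section{Questions and remarks}\label{s.q}

(1) Let $X$ be a rationally connected smooth projective complex variety whose unramified cohomology is universally trivial for every $m$. Is $X$ universally $CH_0$-trivial? Theorem \ref{t3} shows that a counterexample admits no degeneration of the kind considered there.

(2) Our proof gives no useful bound for $N$. One cannot always take $N=0$: a smooth quartic double solid has universally trivial Brauer group, although it may degenerate to the Artin--Mumford threefold. What is the least $q$ in Theorem \ref{t1}, say for quartic fourfolds?

(3) In \cite{no} and \cite{ps}, the obstruction is carried by the intersection of two components of the special fibre. Theorem \ref{t3} does not cover this situation. Does such an obstruction give rise to a nonconstant local class?

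\end{document}
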